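\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{\mathbf b}
\newcommand{\ww}{\mathbf w}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\TV}{\operatorname{T.V.}}

\begin{document}
\title[Entropy solutions near an umbilic state]
{Global Entropy Solutions and the Cohen--Kulsrud Limit for Plane
Magnetohydrodynamic and Elastic Waves near an Umbilic State}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $7\times7$ systems for plane waves in ideal magnetohydrodynamics and in
isotropic thermoelasticity lose strict hyperbolicity when the transverse field
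vanishes. Near such an umbilic state, transverse waves of amplitude $\eps$ are
expected to follow the cubic equation of Cohen--Kulsrud and Brio--Hunter for
times of order $\eps^{-2}$. We justify this approximation beyond the formation
of shocks. Glimm's theorem does not provide the solutions, because the waves are
not small compared with their distance from the umbilic set. We construct global
entropy solutions for outgoing $BV$ data whose scaled transverse profiles stay
away from zero and have arbitrarily large variation. As a consequence, generic
smooth data which are constant near infinity have global entropy solutions when
their amplitude is small. The bounds are uniform in $\eps$, and the scaled
solutions converge to the unique strong entropy solution of the cubic equation.
\end{abstract}
\maketitle

\section{Introduction and Main result}

A plane wave in a perfectly conducting gas, or in an isotropic elastic solid, has
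two transverse components. If the transverse magnetic field or the shear strain
vanishes, no transverse direction is preferred, and two characteristic speeds
coincide in each direction of propagation. Such a state is called umbilic, or
rotationally degenerate. A plasma whose field is parallel to the direction of
propagation is in such a state, and so is an undeformed solid. Cohen and Kulsrud
\cite{CK} derived a cubic equation for weak transverse waves near this state in a
plasma. Brio and Hunter \cite{BH} showed by formal asymptotics that the same
equation governs rotationally invariant waves in general. Its solutions form
shocks, so a justification has to deal with discontinuous solutions of the full
system.

In the Lagrangian coordinate $x$, both media are described by
\begin{equation}\label{sys}
\begin{cases}
v_t-u_x=0,\qquad u_t-(W_v)_x=0,\\[2pt]
\bb_t-\ww_x=0,\qquad \ww_t-(W_\varrho\,\bb)_x=0,\\[2pt]
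\big(W+\frac12u^2+\frac12|\ww|^2\big)_t-\big(uW_v+W_\varrho\,\bb\cdot\ww\big)_x=0.
\end{cases}
\end{equation}
Here $v$ and $u$ are the longitudinal strain and velocity, and
$\bb,\ww\in\R^2\simeq\C$ are the transverse ones. The internal energy
$W=W(v,S,\varrho)$ is a smooth function of $v$, the entropy $S$ and
$\varrho=|\bb|^2/2$. We assume that at a reference point $(\bar v,\bar S,0)$
\begin{equation}\label{hyp}
\begin{gathered}
W_S>0,\qquad a^2:=W_{vv}>0,\qquad W_{vvv}\ne0,\qquad c^2:=W_\varrho>0,
\qquad a\neq c,\\
N:=W_{\varrho\varrho}+\frac{W_{v\varrho}^2}{W_\varrho-W_{vv}}\neq0,
\end{gathered}
\end{equation}
where $a,c>0$, and we put $\Gamma=N/(4c)$.

For magnetohydrodynamics (MHD) with normal field $B_1\ne0$ and transverse field
$\mathbf B$, one takes $\bb=v\mathbf B/B_1$ and $W=e(v,S)+B_1^2\varrho/v$, where
$e$ is the internal energy of the gas. Then $a$ and $c$ are the Lagrangian sound
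and Alfv\'en speeds, and $N=c^4/(\bar v^2(c^2-a^2))$. For a polytropic gas with
any exponent $\gamma>1$, condition \eqref{hyp} therefore reduces to $a\ne c$.

The cubic equation is obtained in the following way. Write $y=(v,u,S)$ and
$\bar y=(\bar v,0,\bar S)$, and introduce the scaled unknowns
\begin{equation}\label{scale}
\bb=\eps b,\qquad \ww=\eps w,\qquad U=(y,b,w),\qquad
z_\pm=\tfrac12\big(b\mp w/c\big).
\end{equation}
Then $b=z_++z_-$. With $\mu=W_\varrho$, the second line of \eqref{sys} reads
\begin{equation}\label{zeq}
\partial_tz_\pm\pm c\,\partial_xz_\pm\pm\frac1{2c}\,\partial_x\big((\mu-c^2)b\big)=0 .
\end{equation}
In a wave with speed close to $\pm c$, the first line of \eqref{sys} suggests
$(c^2-a^2)\,dv\approx W_{v\varrho}\,d\varrho$. Hence
$\mu-c^2\approx2c\eps^2(\Gamma|b|^2+\kappa_\pm)$ with constants $\kappa_\pm$. In
the variables $\tau=\eps^2t$ and $\xi=x\mp ct$, one arrives at the Cohen--Kulsrud
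equation
\begin{equation}\label{CK}
\partial_\tau b_\pm\pm\partial_\xi\big((\Gamma|b_\pm|^2+\kappa_\pm)b_\pm\big)=0 .
\end{equation}
If $U^0=(y^0,b^0,w^0)$ are the initial data, the linear theory predicts for
\eqref{CK} the initial values
\begin{equation}\label{prof}
b^0_\pm(\xi)=z^0_\pm(\xi)+z^0_\mp(\pm\infty).
\end{equation}
We call them the \emph{outgoing profiles}.

\begin{definition}[Entropy solutions]
An entropy solution of \eqref{sys} is a bounded weak solution, continuous in $t$
with values in $L^1_{loc}$, such that $S_t\ge0$ in the sense of distributions. A
strong entropy solution of \eqref{CK} is a bounded weak solution, continuous in
$\tau$ with values in $L^1_{loc}$, such that $r=|b_\pm|$ is a Kruzhkov solution of
$r_\tau\pm(\Gamma r^3+\kappa_\pm r)_\xi=0$.
\end{definition}

Initial data of bounded variation are taken to be right-continuous. We can now
state our results.

\begin{theorem}[Main theorem]\label{main}
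Assume \eqref{hyp}. For every $M\ge1$ there are constants $\delta>0$ and $C$ with
the following properties.

{\rm(i)} Let $0<\eps^2\le\delta$, and let the data satisfy
\begin{gather}
|z^0_\pm|\le M,\quad \TV z^0_++\TV z^0_-\le M,\quad
|z^0_+(x)+z^0_-(x')|\ge \frac1M\ \text{ for }x\le x',\label{D1}\\
\TV\{z^0_+;(-\infty,0)\}+\TV\{z^0_-;(0,\infty)\}\le\delta,\label{D2}\\
d:=\sup|y^0-\bar y|+\TV y^0\le\delta .\label{D3}
\end{gather}
Then \eqref{sys} has a global entropy solution $U^\eps$ with these data, and for
all $t\ge0$
\begin{equation}\label{bounds}
\begin{gathered}
C^{-1}\le|b^\eps|\le C,\qquad |w^\eps|+\TV(b^\eps,w^\eps)(t)\le C,\\
|y^\eps-\bar y|+\TV y^\eps(t)\le C(d+\eps^2).
\end{gathered}
\end{equation}

{\rm(ii)} Suppose also that $(b^0,w^0)$ is independent of $\eps$ and that
$y^0=\bar y+\eps^2y^1$ with a fixed $y^1\in BV(\R)$. Then, as $\eps\to0$,
\begin{equation}\label{conv}
b^\eps\big(\eps^{-2}\tau,\ \xi\pm c\,\eps^{-2}\tau\big)\longrightarrow
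b_\pm(\tau,\xi)\qquad\text{in }L^1_{loc}([0,\infty)\times\R),
\end{equation}
where $b_\pm$ is the unique strong entropy solution of \eqref{CK}--\eqref{prof}.
The constants $\kappa_\pm$ depend on the data only through
$(y^1,b^0,w^0)(\pm\infty)$.
\end{theorem}

Condition \eqref{D2} says that the large transverse waves are moving apart. For
smooth data it can be dropped.

\begin{theorem}\label{smooth}
Assume \eqref{hyp}. Let $(y^1,b^0,w^0)$ be smooth with compactly supported
derivative, and let $y^0=\bar y+\eps^jy^1$ with $j=1$ or $j=2$. If the outgoing
profiles \eqref{prof} have no zeros, then for all small $\eps$ system \eqref{sys}
has a global entropy solution with these data, and
$\sup_t\TV(y,\bb,\ww)(t)=O(\eps)$. If $j=2$, these solutions satisfy \eqref{conv}.
\end{theorem}

\begin{remark}
The hypothesis of Theorem \ref{smooth} is open and dense. Indeed, adding a
constant $\beta\in\C$ to $b^0$ adds $\beta$ to both profiles. So for arbitrary
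data of this form it holds for every $\beta$ outside two compact curves of
measure zero. The field $b^\eps$ itself may vanish, initially or while the two
wave packets cross.
\end{remark}

\begin{remark}
Since $M$ is arbitrary, the field may turn around the umbilic point any number of
times, and its modulus may change by any factor. The constant $\kappa_+$ is given
in \eqref{kappa}. For MHD with $y^1(\pm\infty)=0$ and the same transverse state
$(\bar b,\bar w)$ at both ends, one finds $\kappa_\pm=-\Gamma|\bar b|^2$. We do
not treat outgoing profiles which reach zero, such as those of a compactly
supported perturbation of $\bb=0$. We also make no uniqueness claim for $\eps>0$.
\end{remark}

The main obstacle is that the scaled problem has large data, while the two
transverse speeds in each direction differ only by $O(\eps^2)$. At $\eps=0$,
however, the transverse wave curves of one direction act on $\log b$ by
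translations. Such waves then interact additively, whatever their size, and for
$\eps>0$ the error carries the factor $\eps^2$. We therefore multiply their
interaction potential by $\eps^2$. This device was introduced by Nishida and
Smoller \cite{NS} to perturb Nishida's theorem \cite{N} on isothermal gas; see
also Temple \cite{T}. Kuang, Xiang and Zhang \cite{KXZ} used it to obtain bounds
which are uniform in a scaling limit.

Two further points have to be settled. First, transverse waves of opposite
directions interact with no small factor. We control them by a potential which is
a weighted area under a staircase; for earlier weighted functionals for large
waves, see Schochet \cite{S1}. Second, the entropy inequality alone does not
select a solution of \eqref{CK}. We obtain the inequalities for $|b|$ directly
from the approximate solutions.

We briefly recall what was known. Glimm's theorem \cite{G} requires a variation
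which is small in terms of a neighborhood of strict hyperbolicity.
Freist\"uhler \cite{F1} solved the Riemann problem near rotationally degenerate
states. Model systems such as \eqref{CK} were studied by Keyfitz--Kranzer
\cite{KK} and Liu--Wang \cite{LW}, and their strong entropy solutions by
Freist\"uhler \cite{F2} and Panov \cite{P}. Chen and Kan \cite{CKan} treated
$2\times2$ systems with an umbilic point by compensated compactness. For MHD,
An, Chen and Yin \cite{ACY} followed plane waves up to shock formation. Weakly
nonlinear asymptotics for weak solutions were justified for strictly hyperbolic
systems by DiPerna--Majda \cite{DM} and Schochet \cite{S2}. Chen, Xiang and Zhang
\cite{CXZ} allowed linearly degenerate eigenvalues of constant multiplicity. In
\eqref{sys} the multiplicity is not constant. To our knowledge, neither global
existence nor the limit \eqref{conv} was known in the regime considered here.

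Section 2 constructs the wave curves uniformly in $\eps$, and Section 3 contains
the interaction estimates. In Section 4 we set up the Glimm scheme, prove that a
suitable functional decreases, and pass to the limit. From now on we write
$\nu=\eps^2$.

\section{Riemann problem of the scaled system}

After the substitution \eqref{scale}, system \eqref{sys} depends smoothly on
$\nu$, through $\varrho=\nu|b|^2/2$, and it still makes sense at $\nu=0$. There it
consists of the gas dynamics equations for $y$ and the equations
$b_t=w_x$, $w_t=(\mu(y)b)_x$.

In Sections 2 and 3, the quantity $\log|b|$ and the strengths of transverse waves
range over a fixed bounded interval, which may be large. The quantities $\nu$ and
$|y-\bar y|$ and the strengths of longitudinal waves are small, depending on this
interval. All constants depend only on the interval and on $W$. No bound on $w$
is needed, since the system is invariant under translations of $w$.

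\subsection{Elementary wave curves}
Let $U$ and $\tilde U$ be the left and right states of a jump. Write
$[g]=\tilde g-g$ and $\langle g\rangle=(g+\tilde g)/2$. For a speed $s\ne0$, the
Rankine--Hugoniot conditions are equivalent to
\begin{equation}\label{RH}
\begin{gathered}
{}[u]=-s[v],\qquad [w]=-s[b],\qquad [W_v]=s^2[v],\qquad[\mu b]=s^2[b],\\
[W]=\langle W_v\rangle[v]+\nu\langle\mu b\rangle\cdot[b].
\end{gathered}
\end{equation}
Along a curve of solutions with $U$ fixed, differentiation of the last three
relations gives
\begin{equation}\label{dS}
2W_S(\tilde U)\,d\tilde S=\big([v]^2+\nu|[b]|^2\big)\,d(s^2).
\end{equation}
If $s^2$ is monotone along such a curve issuing from $U$, it follows that its Lax
shocks satisfy $-s[S]\ge0$. This is the entropy inequality.

\emph{Longitudinal waves.} At $\nu=0$ the eigenvalues are $0$, $\pm\sqrt{W_{vv}}$
and the double eigenvalues $\pm\sqrt\mu$. As $a\ne c$, the first three remain
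simple for small $\nu$. One of them is identically zero. The other two are
genuinely nonlinear, because $W_{vvv}\neq0$. Lax's construction \cite{L} of the
wave curve of a simple eigenvalue applies to them and depends smoothly on $\nu$.
We use $[S]$ as the strength of the contact and $[v]$ as the strength of the other
two waves. At $\nu=0$, the $y$-components of these curves are the wave curves of
gas dynamics.

\emph{Rotational waves.} For every $\sigma\in\R$, conditions \eqref{RH} are solved
by
\[
\tilde y=y,\qquad\tilde b=e^{i\sigma}b,\qquad s=\pm\sqrt\mu,\qquad[w]=-s[b].
\]
We regard the strength $\sigma$ as a real number and do not reduce it modulo
$2\pi$.

\emph{Radial waves.} These have $\tilde b=e^\sigma b$, where $\sigma\in\R$ is the
strength. Put $r=|b|$ and $\tilde r=e^\sigma r$. Let $N(y)$ be the expression in
\eqref{hyp} evaluated at $(v,S,0)$.

\begin{lemma}\label{radial}
For each sign of $s$, conditions \eqref{RH} have a solution with
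$\tilde b=e^\sigma b$ which is smooth in $(\sigma,U,\nu)$ and satisfies
\begin{gather}
[y]=O(\nu\sigma),\qquad[\mu]=\tfrac12\nu N(y)[r^2]+O(\nu^2\sigma),\label{rad1}\\
s^2=\mu+\tfrac12\nu N(y)\tilde r(r+\tilde r)+O(\nu^2)
=\tilde\mu+\tfrac12\nu N(y)r(r+\tilde r)+O(\nu^2).\label{rad2}
\end{gather}
Each remainder is the indicated factor times a smooth function.
\end{lemma}

\begin{proof}
Write $([v],[S],[\varrho])=\nu(e^\sigma-1)(h_1,h_2,h_3)$, so that
$h_3=r(r+\tilde r)/2$. For a smooth function $g(v,S,\varrho)$, the quotient
$[g]/(\nu(e^\sigma-1))$ is smooth in $(h_1,h_2,\sigma,U,\nu)$. At $\nu=0$ it equals
$g_vh_1+g_Sh_2+g_\varrho h_3$. The relation $[\mu b]=s^2[b]$ gives
\begin{equation}\label{s2}
s^2=\mu+\frac{e^\sigma[\mu]}{e^\sigma-1}=\tilde\mu+\frac{[\mu]}{e^\sigma-1}.
\end{equation}
Insert this in the relation for $[W_v]$, and divide that relation and the one for
$[W]$ by $\nu(e^\sigma-1)$. We obtain two smooth equations for $(h_1,h_2)$. At
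$\nu=0$ they are
\[
W_{vv}h_1+W_{vS}h_2+W_{v\varrho}h_3=\mu h_1,\qquad W_Sh_2=0 .
\]
This linear system is nonsingular by \eqref{hyp}. The implicit function theorem
gives a smooth solution with $h_2=O(\nu)$ and
$h_1=W_{v\varrho}h_3/(\mu-W_{vv})+O(\nu)$. Hence
$[\mu]=\nu(e^\sigma-1)(N(y)h_3+O(\nu))$. Together with \eqref{s2}, this proves
\eqref{rad1} and \eqref{rad2}.
\end{proof}

The tangent to this curve at $\sigma=0$ is an eigenvector. It is smooth in
$(U,\nu)$, and its eigenvalue $\pm\lambda$ satisfies
$\lambda^2=\mu+\nu N(y)r^2+O(\nu^2)$. On its integral curves we have
$\tilde b=e^\sigma b$ and \eqref{rad1}, and the derivative of $\lambda^2$ is
$3\nu N(y)r^2+O(\nu^2)$. On the curve of Lemma \ref{radial}, the derivative
$\partial_\sigma(s^2)$ has the sign of $N$ for $\nu>0$, and
\begin{align*}
s^2-\lambda(U)^2&=\tfrac12\nu[r]\big(N(y)(2r+\tilde r)+O(\nu)\big),\\
\lambda(\tilde U)^2-s^2&=\tfrac12\nu[r]\big(N(y)(r+2\tilde r)+O(\nu)\big).
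\end{align*}
Here we used that both differences vanish at $\sigma=0$. Thus, for $\nu>0$, the
jump is a Lax shock when $sN\sigma<0$, and it satisfies the entropy inequality by
\eqref{dS}. For the other sign of $\sigma$ we follow the integral curve, which
gives a centered rarefaction wave. By \eqref{rad2}, all squared speeds in a radial
wave lie above the value of $\mu$ on either side of the wave if $N>0$ and the wave
is a shock, and below it if $N<0$. For a rarefaction the same is true of the
squared speed of each edge and the value of $\mu$ at that edge. A radial and a
rotational wave of one direction can therefore always be placed side by side, in
an order fixed by the sign of $N$.

We number the seven families by increasing speed. Let $\cL$ be the set of the three
longitudinal indices. Let $\cT_+$ and $\cT_-$ be the right-going and the
left-going transverse indices; each is a pair of consecutive integers. Denote by
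$\Psi_k(\sigma)U$ the right state of the $k$-wave with strength $\sigma$ and left
state $U$. We have shown the following facts.
\begin{itemize}
\item[(P1)] $\Psi_k$ is $C^1$ in $(\sigma,U,\nu)$, and smooth on $\{\sigma\ge0\}$
and on $\{\sigma\le0\}$. If neither wave is a shock, then
$\Psi_k(\sigma')\Psi_k(\sigma)=\Psi_k(\sigma+\sigma')$.
\item[(P2)] At $\nu=0$ and for $k\in\cL$, the $y$-component of $\Psi_k(\sigma)U$
depends only on $\sigma$ and $y$.
\item[(P3)] At $\nu=0$ and for $k\in\cT_\pm$, the map $\Psi_k(\sigma)$ is
\begin{equation}\label{group}
(y,b,w)\mapsto\big(y,\ e^\alpha b,\ w\mp\sqrt{\mu(y)}\,(e^\alpha-1)b\big),
\end{equation}
with $\alpha=\sigma$ for the radial family and $\alpha=i\sigma$ for the rotational
family. For each sign, \eqref{group} is an action of the additive group $\C$.
\end{itemize}

\subsection{Riemann solutions}
For $\sigma\in\R^7$ put $\Phi(\sigma)U=\Psi_7(\sigma_7)\cdots\Psi_1(\sigma_1)U$.
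For $\nu>0$, these seven waves form a self-similar entropy solution with states
$U$ and $\Phi(\sigma)U$. We call it the \emph{fan} $\sigma$. We write
$|\sigma|=\sum|\sigma_k|$, and we denote the partial sums over $\cL$ and $\cT_\pm$
by $|\sigma|_\cL$ and $|\sigma|_\pm$. The $y$-component of a vector $E$ is denoted
by $E^y$.

\begin{proposition}\label{inv}
If $|E|$ is small, there is a unique $\sigma^*$ near $\sigma$ such that
$\Phi(\sigma^*)U=\Phi(\sigma)U+E$. It satisfies
\[
|\sigma^*-\sigma|\le C|E|,\qquad|\sigma^*-\sigma|_\cL\le C\big(|E^y|+\nu|E|\big).
\]
\end{proposition}

\begin{proof}
Consider first $\nu=0$ and $|\sigma|_\cL=0$. By (P2) and (P3), the Jacobian
$D_\sigma\Phi$ is block triangular. Its longitudinal block consists of the three
eigenvectors of gas dynamics, so it is invertible. Let $\alpha_\pm\in\C$ be the
parameters of the two transverse pairs. The middle field $b_m$ and the right state
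are
\begin{equation}\label{explicit}
b_m=e^{\alpha_-}b,\qquad\tilde b=e^{\alpha_+}b_m,\qquad
\tilde w=w+\sqrt\mu\,(2b_m-b-\tilde b).
\end{equation}
Since $b\ne0$, the map $(\alpha_-,\alpha_+)\mapsto(\tilde b,\tilde w)$ is a local
diffeomorphism everywhere. By compactness, $D_\sigma\Phi$ is uniformly invertible
on the whole range under consideration. The inverse function theorem gives
$\sigma^*$ and the first estimate.

The $y$-component of $\Phi(\sigma)U$ is the Riemann map of gas dynamics plus $\nu$
times a Lipschitz function of $\sigma$. The former is a bi-Lipschitz function of
the longitudinal strengths alone. This gives the second estimate.
\end{proof}

\section{Local interaction estimates}

An $i$-wave and a $j$-wave to its right are \emph{approaching} if $i>j$, or if
$i=j$ and at least one of them is a shock. Let a fan $\sigma$ be followed on its
right by a fan $\sigma'$. We split the sum $q$ of $|\sigma_i||\sigma'_j|$ over
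approaching pairs as
\[
q=q_\times+q_\parallel+q_m+q_\ell .
\]
Here $q_\times=|\sigma|_+|\sigma'|_-$ collects the transverse pairs of opposite
directions, and $q_\parallel$ those of the same direction. The pairs with exactly
one longitudinal wave form $q_m$, and the pairs with two form $q_\ell$. Put
\[
\omega=q_\times+q_m+q_\ell+\nu q_\parallel .
\]
Note that $\omega$ can be small when $q_\parallel$ is large.

\begin{lemma}\label{inter}
If $\omega$ is small, there is a fan $\sigma^*$ with
$\Phi(\sigma^*)U=\Phi(\sigma')\Phi(\sigma)U$ and
\begin{equation}\label{int}
|\sigma^*-\sigma-\sigma'|\le C_1\omega,\qquad
|\sigma^*-\sigma-\sigma'|_\cL\le C_1(q_\ell+\nu q).
\end{equation}
\end{lemma}

\begin{proof}
Let $E(\sigma,\sigma')=\Phi(\sigma')\Phi(\sigma)U-\Phi(\sigma+\sigma')U$. The two
branches in (P1) match to first order identically in $(U,\nu)$. Hence both $E$ and
$\partial_\nu E$ have Lipschitz gradients in $(\sigma,\sigma')$.

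Let $\sigma_{\le i}$ be $\sigma$ with the entries of index greater than $i$
replaced by zero, and define $\sigma_{<i}$, $\sigma'_{\ge j}$, $\sigma'_{>j}$ in
the same way. Since $E(\sigma,0)=E(0,\sigma')=0$, we have $E=\sum_{i,j}E_{ij}$,
where
\[
E_{ij}=E(\sigma_{\le i},\sigma'_{\ge j})-E(\sigma_{<i},\sigma'_{\ge j})
-E(\sigma_{\le i},\sigma'_{>j})+E(\sigma_{<i},\sigma'_{>j}).
\]
If the pair $(i,j)$ is not approaching, all four terms vanish by (P1). In any case
$E_{ij}$ is a second difference in the variables $\sigma_i$ and $\sigma_j'$, so
\[
|E_{ij}|+|\partial_\nu E_{ij}|\le C|\sigma_i||\sigma'_j|.
\]

Now let $\nu=0$. If $i$ and $j$ belong to the same pair $\cT_\pm$, only maps of
that pair have to be reordered and combined in the four terms. By (P3) the terms
vanish. If $i$ or $j$ is transverse, then $E^y_{ij}=0$, because $E^y$ does not
depend on the transverse strengths. Integrating in $\nu$, we obtain
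\[
|E|\le C\omega,\qquad|E^y|\le C(q_\ell+\nu q).
\]
Proposition \ref{inv}, applied at $\sigma+\sigma'$, gives \eqref{int}.
\end{proof}

\section{Global entropy solutions and the weakly nonlinear limit}

Let $M$ be given and put $R=3M^2+\log(2M)+2$. We use Sections 2 and 3 with the
interval $[-R-1,R+1]$. Constants may now depend on $M$, but not on $\delta$, $\nu$
or the mesh. We assume $0<\nu\le\delta$ and \eqref{D1}--\eqref{D3}.

\subsection{Glimm scheme for the scaled system}
Let $\Delta x=\Lambda\Delta t$, where the fixed number $\Lambda$ exceeds the
absolute values of all wave speeds. Let $\theta_1,\theta_2,\dots$ be independent
and uniformly distributed in $(-1,1)$. At time $t_n=n\Delta t$, fans issue from
the points $j\Delta x$ with $j+n$ even.

\emph{Step 1.} We sample $U^0$ at the points $j\Delta x$ with $j$ odd and
$|j|\le\Delta x^{-2}$, and extend the resulting step function by constants. For
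two consecutive sampling points $x<x'$, put
\[
b_m=z^0_+(x)+z^0_-(x'),\qquad\alpha_-=\operatorname{Log}\frac{b_m}{b^0(x)},\qquad
\alpha_+=\operatorname{Log}\frac{b^0(x')}{b_m},
\]
with principal logarithms. Let $\sigma^0$ be the fan with these transverse
parameters and no longitudinal waves. The fields $b^0(x)$, $b_m$ and $b^0(x')$
have modulus at least $1/M$. Therefore
\begin{equation}\label{init}
|\sigma^0|_\pm\le3M\,|z^0_\pm(x')-z^0_\pm(x)| .
\end{equation}
By \eqref{explicit}, $\sigma^0$ produces exactly the required change of $(b,w)$
when $\nu=0$ and $y=\bar y$. So $E=U^0(x')-\Phi(\sigma^0)U^0(x)$ satisfies
\[
|E|\le|y^0(x')-y^0(x)|+C\delta|\sigma^0|,\qquad
|E^y|\le|y^0(x')-y^0(x)|+C\nu|\sigma^0|.
\]
Proposition \ref{inv} corrects $\sigma^0$ to a fan which joins the two states.
This defines the approximate solution for $0\le t<t_1$.

\emph{Step 2.} At time $t_n$, each fan is \emph{split} into two fans at the state
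found on the ray of speed $\theta_n\Lambda$. The left part is moved by $-\Delta x$
and the right part by $\Delta x$. The two parts which arrive at the same point are
then \emph{merged} by Lemma \ref{inter}.

This is Glimm's scheme, except that the incoming waves determine the branch of the
rotation angles. Only finitely many fans are nontrivial at each step, so we may
perform the mergers one at a time.

\subsection{Glimm-type functional and global existence}
A \emph{configuration} is a finite sequence of consecutive fans, viewed as a list
of waves from left to right. Let $V_\cL$ and $V_\cT$ be the total strengths of its
longitudinal and transverse waves. Let $Q_\parallel$, $Q_m$ and $Q_\ell$ be the
sums of the products of absolute strengths over all approaching pairs of the
corresponding kind.

For the remaining pairs we draw a staircase in the quadrant $p,m\ge0$. It starts
on the $m$-axis, at a height equal to the total strength of the $\cT_-$-waves. As
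we read the list, each $\cT_+$-wave moves it to the right and each $\cT_-$-wave
moves it down, by the absolute strength of the wave. Let $D$ be the region under
the staircase. Its area is the usual interaction potential between $\cT_+$ and
$\cT_-$. Define
\begin{gather*}
Q_\times=\iint_De^{K(p+m)}\,dp\,dm,\qquad
G=Q_\times+K_1Q_m+K_2\big(Q_\ell+\nu Q_\parallel\big),\\
K=8C_1,\qquad K_1=e^{KR},\qquad K_2=K_1(1+C_1R).
\end{gather*}
Splitting a fan changes none of these quantities. We call a configuration
\emph{admissible} if
\[
V_\cT\le R,\qquad V_\cL\le\sqrt\delta,\qquad G\le\sqrt\delta,
\]
and if all its states satisfy $|\log|b||\le R$ and $|y-\bar y|\le\sqrt\delta$. For
two adjacent fans we have $\omega\le G$. Hence, for small $\delta$, any two adjacent
fans of an admissible configuration can be merged.

\begin{lemma}\label{decr}
If $\delta$ is small, such a merger satisfies $\Delta G\le-\omega/2$.
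\end{lemma}

\begin{proof}
We begin with $Q_\times$. Let $p_0$ be the total $\cT_+$-strength to the left of
the two fans, and $m_0$ the total $\cT_-$-strength to their right. Put
$A=e^{K(p_0+m_0)}$, so that $1\le A\le K_1$.

First exchange the $\cT_+$-waves of the left fan with the $\cT_-$-waves of the
right fan. This removes from $D$ a rectangle of area $q_\times$ with lower left
corner $(p_0,m_0)$. So $Q_\times$ decreases by at least $Aq_\times$. The two fans
now contribute a downward step of some length $m$, followed by a step to the right
of some length $p$. With the rest of the list fixed, the value of $Q_\times$ is
\begin{align*}
I(p,m)={}&I_0+I_1e^{Kp}+I_2e^{Km}
+K^{-2}e^{Kp_0}(e^{Km_0}-1)(e^{Kp}-1)\\
&+K^{-2}e^{Km_0}(e^{Kp_0}-1)(e^{Km}-1).
\end{align*}
The constants $I_0,I_1,I_2\ge0$ come from pairs lying, respectively, on opposite
sides of the two fans, to their right, and to their left. Consequently
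\[
0\le\partial_pI\le KI+A/K,\qquad0\le\partial_mI\le KI+A/K .
\]
Cancellation within a family shortens the two steps and does not increase $I$. By
\eqref{int}, the errors lengthen them by at most $C_1\omega$ in total. Since
$KC_1\omega\le1$ for small $\delta$, Gronwall's inequality yields
\begin{equation}\label{dQx}
\begin{split}
\Delta Q_\times&\le-Aq_\times+2C_1\omega\,(KQ_\times+A/K)\\
&\le-\tfrac34q_\times+\tfrac14K_1(q_m+q_\ell+\nu q_\parallel)+C\sqrt\delta\,\omega .
\end{split}
\end{equation}

The other potentials are treated as in \cite{G}. In each family, both the absolute
strength and the shock strength are subadditive up to the error in \eqref{int}.
Using $q\le\omega+q_\parallel$, we get
\begin{align}
\Delta Q_m&\le-q_m+C_1V_\cL\,\omega+C_1R\,(q_\ell+\nu q_\parallel+\nu\omega),
\label{dQm}\\
\Delta Q_\ell&\le-q_\ell+C_1V_\cL(q_\ell+\nu q),\qquad
\Delta Q_\parallel\le-q_\parallel+C_1R\,\omega .\label{dQl}
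\end{align}
Add \eqref{dQx}--\eqref{dQl} with the weights in $G$. By the choice of $K_2$,
\[
\Delta G\le-\tfrac34q_\times-\tfrac34K_1(q_m+q_\ell+\nu q_\parallel)
+C\sqrt\delta\,\omega\le-\tfrac12\omega .\qedhere
\]
\end{proof}

\begin{proposition}\label{stab}
If $\delta$ is small, the approximate solutions exist for all time and satisfy
\eqref{bounds}. Moreover $V_\cT\le R$ and $V_\cL\le C(d+\nu)$, and the sums over
all mergers satisfy
\begin{equation}\label{sums}
\sum\omega\le C\delta,\qquad\sum(q_\ell+\nu q)\le C(d+\nu).
\end{equation}
\end{proposition}

\begin{proof}
By Step 1, the initial configuration has $V_\cT\le3M^2+C\delta$ and
$V_\cL\le C(d+\nu)$. Of any two initial fans, either the left one is determined by
data in $x<0$, or the right one by data in $x>0$. So \eqref{D2} and \eqref{init}
give $Q_\times\le C\delta$, and hence $G\le C\delta$ initially.

Suppose that all configurations before a given one are admissible. Lemma
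\ref{decr} shows that the given one has $G\le C\delta$, and that
$\sum\omega\le C\delta$ over the preceding mergers. By \eqref{int}, it has
$V_\cT\le3M^2+C\delta$ and $V_\cL\le C\delta$. Its leftmost state is a value of
$U^0$. Across a transverse wave of strength $\sigma$, the quantity $\log|b|$
changes by at most $|\sigma|$, and $y$ changes by $O(\nu|\sigma|)$. Across a
longitudinal wave both change by $O(|\sigma|)$. Thus
\[
|\log|b||\le\log(2M)+3M^2+C\delta,\qquad|y-\bar y|\le C\delta .
\]
For small $\delta$ the configuration is admissible. By induction, all
configurations are admissible, and the first sum in \eqref{sums} is bounded as
stated.

The second inequality in \eqref{dQl} now gives $\sum q\le C$. The first gives
$\Delta Q_\ell\le-q_\ell/2+\nu q$, and the second bound in \eqref{sums} follows.
Then $V_\cL\le C(d+\nu)$ by \eqref{int}. Since $\TV y\le C(V_\cL+\nu V_\cT)$ and
$\TV(b,w)\le C(V_\cL+V_\cT)$, we obtain \eqref{bounds}.
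\end{proof}

For the limit $\eps\to0$ we need to know that the other waves spend little time
near the lines $x=\pm ct$. Let $\sigma^{n,j}$ be the fan at $(t_n,j\Delta x)$, and
set
\[
J_\pm=\sum_{n\le\Delta t^{-2}}\Delta t\sum_j
\frac{|\sigma^{n,j}|_\mp+(d+\nu)^{-1}|\sigma^{n,j}|_\cL}{1+(j\Delta x\mp ct_n)^2}.
\]

\begin{lemma}\label{trans}
For $\Delta t\le1$, the expectations of $J_+$ and $J_-$ are at most $C$.
\end{lemma}

\begin{proof}
By symmetry we consider $J_+$. Fix $k\in\cT_-\cup\cL$. There is $c_0>0$ such that
the speeds of $k$-waves are either all below $c-c_0$ or all above $c+c_0$. Put
$\psi(\xi)=\frac\pi2+\arctan\xi$ in the first case and
$\psi(\xi)=\frac\pi2-\arctan\xi$ in the second. Let
\[
\xi_{n,j}=j\Delta x-ct_n,\qquad Z_n=\sum_j|\sigma^{n,j}_k|\,\psi(\xi_{n,j}).
\]
A discontinuity, or an element of a rarefaction, with speed $s$ is moved to the
right with probability $(1+s/\Lambda)/2$. Its mean displacement in $\xi$ is
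therefore $(s-c)\Delta t$. Let $\rho_n$ be the sum of the errors
$|\sigma^*_k-\sigma_k-\sigma'_k|$ over the mergers at time $t_{n+1}$. Taylor's
formula gives
\[
\mathbb E(Z_{n+1}-Z_n)\le\mathbb E\Big(-c_0\Delta t\sum_j
\frac{|\sigma_k^{n,j}|}{1+\xi_{n,j}^2}+C\Delta t^2\sum_j|\sigma_k^{n,j}|
+\pi\rho_n\Big).
\]
By Proposition \ref{stab}, both $\sum_j|\sigma_k^{n,j}|$ and $\sum_n\rho_n$ are at
most $C$, and at most $C(d+\nu)$ if $k\in\cL$. Summing over $n\le\Delta t^{-2}$
proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,{\rm(i)}]
Fix $\eps$. For $F\in C^1$ and a test function $\varphi$, the sampling error is
\[
\mathcal R(F,\varphi)=\sum_{n\ge1}\int\big(F(U(t_n+,x))-F(U(t_n-,x))\big)
\varphi(t_n,x)\,dx .
\]
The total variation is uniformly bounded, so Glimm's consistency argument \cite{G}
gives $\mathbb E|\mathcal R(F,\varphi)|^2\to0$ as $\Delta x\to0$. By Lemma
\ref{trans}, a bound $J_++J_-\le C$ holds with probability at least $1/2$. We can
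therefore choose mesh sizes $\Delta x\to0$, and a sampling sequence for each of
them, such that
\begin{equation}\label{choice}
J_++J_-\le C\qquad\text{and}\qquad\mathcal R(F,\varphi)\to0
\end{equation}
for a countable dense set of pairs $(F,\varphi)$. This extends to all pairs,
because $|\mathcal R|\le CT\|F\|_{C^1}\|\varphi\|_\infty$ when $\varphi$ vanishes
for $t\ge T$.

By Helly's theorem, a subsequence converges in $L^1_{loc}$ to a function $U^\eps$.
It is Lipschitz in $t$ with values in $L^1_{loc}$, takes the initial data, and
satisfies \eqref{bounds}. Between the sampling times the approximations are exact
entropy solutions. Taking for $F$ the conserved densities and $S$, we conclude
that $U^\eps$ is an entropy solution.
\end{proof}

\subsection{Convergence to the Cohen--Kulsrud equation}
Put $Y=(Y_1,Y_2,Y_3)=(y-\bar y)/\nu$. To cover both theorems, we let the data
depend on $\eps$.

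\begin{proposition}\label{limit}
Let $U^\eps$ be the solutions just constructed, for data with a fixed $M$ and
$d=O(\nu)$. Suppose that $z_\pm^\eps(0,\cdot)\to z^0_\pm$ uniformly. Suppose also
that $(Y,b,w)(0,x)$ converges as $x\to\pm\infty$, uniformly in $\eps$, to limits
which do not depend on $\eps$. Then \eqref{conv} holds, with constants
$\kappa_\pm$ determined by these limits.
\end{proposition}

\begin{proof}
The reflection $(x,u,w)\mapsto(-x,-u,-w)$ exchanges the two signs. So we work with
$\tau=\nu t$ and $\xi=x-ct$. Put $\zeta=z_-^0(+\infty)$ and
\begin{equation}\label{chi}
\chi=\frac{\mu-c^2}{2c\nu}-\Gamma|b|^2=\chi^0(Y,b)+O(\nu),
\end{equation}
where
\[
\chi^0(Y,b)=\frac1{2c}\Big(\overline W_{v\varrho}Y_1+\overline W_{S\varrho}Y_3
+\tfrac12\overline W_{\varrho\varrho}|b|^2\Big)-\Gamma|b|^2
\]
and a bar denotes evaluation at the reference point. By \eqref{bounds}, the
functions $Y,b,w,\chi$ and their variations in $\xi$ are bounded uniformly in
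$\tau$ and $\eps$. The same holds for the approximate solutions.

\emph{Step 1: compactness.} With $H=(\Gamma|b|^2+\chi)b$, equations \eqref{zeq}
become
\begin{equation}\label{slow}
\partial_\tau z_++\partial_\xi H=0,\qquad
\partial_\tau z_-=\frac{2c}\nu\,\partial_\xi z_-+\partial_\xi H .
\end{equation}
All transverse speeds are now $\pm c+O(\nu)$, and $N(y)=4c\Gamma+O(\nu)$. From
$[w]=-s[b]$, its differential form for rarefactions, and \eqref{rad1}, the
variations across a wave per unit strength are as follows:
\begin{equation}\label{table}
\begin{array}{c|ccc}
&z_+&z_-&\chi\\\hline
\cT_+&O(1)&O(\nu)&O(\nu)\\
\cT_-&O(\nu)&O(1)&O(\nu)\\
\cL&O(1)&O(1)&O(1/\nu)
\end{array}
\end{equation}
Fix a rectangle $B=(0,\tau_1)\times(-L,L)$. For small $\Delta x$, the bound on
$J_+$ in \eqref{choice} gives
\begin{equation}\label{few}
\int_0^{\tau_1}\Big(\sum_{\cT_-}|\sigma|+\frac1\nu\sum_{\cL}|\sigma|\Big)d\tau
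\le C_B\,\nu ,
\end{equation}
where the sums run over the waves which meet $\{|\xi|\le L\}$ at time $\tau$.
Together with \eqref{table}, this yields
\begin{equation}\label{zvar}
|\partial_\xi z_-|(B)\le C_B\,\nu
\end{equation}
for the approximations, and hence for $U^\eps$. By \eqref{slow}, both $z_+$ and
$z_-$ are bounded in $BV(B)$. Along a subsequence, $(b,w)$ therefore converges in
$L^1_{loc}$, and $Y$ converges weakly-$*$ in $L^\infty$.

\emph{Step 2: the limits of $z_-$ and $\chi$.} Subtract
$\overline W_v(v_t-u_x)$ from the energy equation. Divide it and the two
longitudinal equations by $\nu$, and drop constants. The system takes the form
$f_t+g_x=0$, where $f=f^0+O(\nu)$, $g=g^0+O(\nu)$ and
\begin{align*}
f^0&=\big(Y_1,\ Y_2,\ b,\ w,\ \overline W_SY_3+\tfrac12c^2|b|^2+\tfrac12|w|^2\big),\\
g^0&=-\big(Y_2,\ a^2Y_1+\overline W_{vS}Y_3+\tfrac12\overline W_{v\varrho}|b|^2,\
w,\ c^2b,\ c^2b\cdot w\big).
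\end{align*}
Both $f$ and $g$ have uniformly bounded variation in $x$.

We first use the coarse variables $(\tau,X)=(\nu t,\nu x)$. In these variables
$f$, and hence $(Y,b,w)$, is precompact in $L^1_{loc}$. Every limit solves
$f^0_\tau+g^0_X=0$, with the Riemann data formed by the states at $\pm\infty$.
This solution is unique. Indeed, $(b,w)$ solves the linear wave equation and so
conserves its own energy. It follows that $\partial_\tau Y_3=0$, and then
$(Y_1,Y_2)$ solves a linear system with a known source. By uniqueness the solution
is self-similar, so it is constant between the rays $X/\tau\in\{0,\pm a,\pm c\}$.
Let $(Y^*,b^*,w^*)$ be its value just to the right of $X=c\tau$. Then
$z_-^*=\zeta$. Define
\begin{equation}\label{kappa}
\kappa_+=\chi^0(Y^*,b^*).
\end{equation}

We return to the variables $(\tau,\xi)$, in which $\nu f_\tau+(g-cf)_\xi=0$. Take
$\varphi\in C_c^\infty(0,\infty)$ and $\vartheta\in C_c^\infty(\R)$. Take a smooth
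function $\Theta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For
$\ell>0$, test the equation with
$\varphi(\tau)\,\Theta(\nu\xi/\ell)\int_{-\infty}^\xi\vartheta$. For small $\nu$ we
get
\[
\iint(g-cf)\varphi\,\vartheta\,d\xi\,d\tau+\Big(\int\vartheta\Big)
\iint(g-cf)\varphi\,\frac\nu\ell\,\Theta'\Big(\frac{\nu\xi}\ell\Big)d\xi\,d\tau
=O(\ell+\nu).
\]
The second integrand is supported in $\ell\le X-c\tau\le2\ell$. If $\ell$ is small,
the coarse limit equals $(Y^*,b^*,w^*)$ on this support. Let $\nu\to0$ and then
$\ell\to0$. As $f^0$ and $g^0$ are affine in $Y$, the limit $(Y,b,w)$ of Step 1
satisfies
\[
(g^0-cf^0)(Y,b,w)=(g^0-cf^0)(Y^*,b^*,w^*)\qquad\text{a.e.}
\]
The third component of $g^0-cf^0$ is $-2cz_-$, so $z_-=\zeta$. The last is
$-c(\overline W_SY_3+2c^2|z_-|^2)$, so $Y_3=Y_3^*$. The first two then give
\[
(c^2-a^2)(Y_1-Y_1^*)=\tfrac12\overline W_{v\varrho}\big(|b|^2-|b^*|^2\big).
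\]
By the definition of $\Gamma$, this means that $\chi^0(Y,b)=\kappa_+$. Thus
$z_-\to\zeta$ strongly and $\chi\rightharpoonup\kappa_+$ weakly-$*$.

We can now pass to the limit in the first equation of \eqref{slow}. The limit
$b_+$ of $b$ is a weak solution of \eqref{CK}--\eqref{prof}. It is Lipschitz in
$\tau$ with values in $L^1_{loc}$, and $C^{-1}\le|b_+|\le C$.

\emph{Step 3: entropy inequalities for the modulus.} Let $\eta$ be smooth and
convex, and let $\phi'(r)=3\Gamma r^2\eta'(r)$. Choose smooth functions $F$ and
$P$ on $\C$ which equal $\eta(|b|)$ and $\phi(|b|)$ for $C^{-1}\le|b|\le C$. For an
approximate solution, consider between the sampling times the measure
\[
\mathfrak m=\partial_\tau F(z_++\zeta)
+\partial_\xi\big(P(z_++\zeta)+\chi F(z_++\zeta)\big).
\]
A discontinuity with speed $s$ contributes to $\mathfrak m$, per unit of $\tau$,
the amount
\begin{equation}\label{prod}
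-\frac{s-c}\nu\,[F]+[P+\chi F].
\end{equation}
A rarefaction contributes the integral of the corresponding differential. By
\eqref{table}, the contribution is $O(|\sigma|)$ for a $\cT_-$-wave and
$O(|\sigma|/\nu)$ for an $\cL$-wave. By \eqref{few}, these waves contribute
$O(\nu)$ in $B$ altogether.

For a $\cT_+$-wave, $(s-c)/\nu$ is bounded. By \eqref{table}, we may replace the
argument $z_++\zeta$ by $b$ and freeze $\chi$, at the cost
$O\big((\nu+|z_--\zeta|)|\sigma|\big)$. After this, a rotational wave contributes
nothing. For a radial shock, \eqref{rad2} and \eqref{chi} give
\[
\frac{s-c}\nu=\chi+\Gamma(r^2+r\tilde r+\tilde r^2)+O(\nu).
\]
So \eqref{prod} equals $[\phi]-\Gamma\frac{[r^3]}{[r]}[\eta]$, up to an error of
the same size. This quantity is nonpositive. Indeed $\Gamma[r]<0$, so the jump
from $r$ to $\tilde r$ is an entropy shock for the scalar flux $\Gamma r^3$ on
$r>0$. In a radial rarefaction $(\lambda-c)/\nu=\chi+3\Gamma r^2+O(\nu)$, and the
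main term vanishes.

Hence, for a test function $\varphi\ge0$ supported in $B$,
\[
\langle\mathfrak m,\varphi\rangle
\le C_\varphi\Big(\nu+\int_0^{\tau_1}\sup_{|\xi|<L}|z_--\zeta|\,d\tau\Big)
\le C_\varphi\big(\nu+\|z_--\zeta\|_{L^1(B)}\big),
\]
where the last step uses \eqref{zvar}. Let $\Delta x\to0$; the sampling errors
disappear by \eqref{choice}. Then let $\eps\to0$ and use Step 2. For $r=|b_+|$ we
obtain
\[
\partial_\tau\eta(r)+\partial_\xi\big(\phi(r)+\kappa_+\eta(r)\big)\le0 .
\]
So $b_+$ is a strong entropy solution.

\emph{Step 4: uniqueness.} This is known \cite{F2,P}; when $r\ge C^{-1}$ the
argument is short. The modulus $r$ is unique by Kruzhkov's theorem \cite{Kr}.
Define $\Xi$ by $\Xi_\xi=r$, $\Xi_\tau=-(\Gamma r^2+\kappa_+)r$ and $\Xi(0,0)=0$.
The change of variables $(\tau,\xi)\mapsto(\tau,\Xi)$ is bi-Lipschitz. Testing
\eqref{CK} with functions of $(\tau,\Xi)$ shows that $b_+/r$ depends only on
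$\Xi$. It is therefore determined by the initial data. Since the limit is unique,
the whole family converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,{\rm(ii)}]
The data satisfy the hypotheses of Proposition \ref{limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
Let the derivatives of the data be supported in $[-L,L]$, and fix $T>L/c$. Put
$\Sigma=(W_v,W_\varrho\bb)$, and let $\mathsf H$ be the Hessian of $W$ with respect
to $(v,\bb)$. It is positive definite near the reference state. For smooth
solutions, \eqref{sys} is equivalent to the symmetric hyperbolic system
\[
\mathsf H^{-1}\Sigma_t=(u,\ww)_x,\qquad(u,\ww)_t=\Sigma_x,\qquad S_t=0 ,
\]
whether or not $\bb$ vanishes. By the classical $H^3$ theory \cite{Ka} and finite
propagation speed, for small $\eps$ there is a smooth solution on $[0,T]$, and
$\eps^{-1}(y-\bar y,\bb,\ww)$ is bounded in $H^3_{loc}$. The latter function solves
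the linearized system up to a source which is $O(\eps)$ in $H^2$ and has a fixed
compact support. It therefore differs from the linear solution by $O(\eps)$, both
in the supremum norm and in total variation. In these norms,
\[
z_\pm(T,x)=z_\pm^0(x\mp cT)+O(\eps),\qquad y(T,\cdot)-\bar y=O(\eps^j).
\]

The function $z^0_+(x-cT)$ is constant for $x\le0$, and $z^0_-(x'+cT)$ is constant
for $x'\ge0$. If $x\le x'$, at least one of these two cases occurs. Thus
$z^0_+(x-cT)+z_-^0(x'+cT)$ is a value of $b^0_-$ or of $b^0_+$, and these profiles
are bounded away from zero. So the state at time $T$ satisfies \eqref{D1} with a
fixed $M$. It satisfies \eqref{D2} and \eqref{D3} for small $\eps$. Theorem
\ref{main}\,(i) continues the solution for all $t\ge T$, with the stated bound.

If $j=2$, Proposition \ref{limit} applies with initial time $T$. The profiles at
that time converge to $b_\pm^0$ in the coordinates $\xi=x\mp ct$, and the shift of
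$\tau$ by $\eps^2T$ disappears in the limit. This proves \eqref{conv}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACY} X. An, H. Chen, S. Yin,
Low regularity ill-posedness and shock formation for 3D ideal compressible MHD,
arXiv:2110.10647.

\bibitem{BH} M. Brio, J. K. Hunter,
Rotationally invariant hyperbolic waves,
Comm. Pure Appl. Math., 43 (1990), 1037--1053.

\bibitem{CKan} G.-Q. Chen, P.-T. Kan,
Hyperbolic conservation laws with umbilic degeneracy I,
Arch. Rational Mech. Anal., 130 (1995), 231--276.

\bibitem{CXZ} G.-Q. Chen, W. Xiang, Y. Zhang,
Weakly nonlinear geometric optics for hyperbolic systems of conservation laws,
Comm. Partial Differential Equations, 38 (2013), 1936--1970.

\bibitem{CK} R. H. Cohen, R. M. Kulsrud,
Nonlinear evolution of parallel-propagating hydromagnetic waves,
Phys. Fluids, 17 (1974), 2215--2225.

\bibitem{DM} R. J. DiPerna, A. Majda,
The validity of nonlinear geometric optics for weak solutions of conservation laws,
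Comm. Math. Phys., 98 (1985), 313--347.

\bibitem{F1} H. Freist\"uhler,
Rotational degeneracy of hyperbolic systems of conservation laws,
Arch. Rational Mech. Anal., 113 (1991), 39--64.

\bibitem{F2} H. Freist\"uhler,
On the Cauchy problem for a class of hyperbolic systems of conservation laws,
J. Differential Equations, 112 (1994), 170--178.

\bibitem{G} J. Glimm,
Solutions in the large for nonlinear hyperbolic systems of equations,
Comm. Pure Appl. Math., 18 (1965), 697--715.

\bibitem{Ka} T. Kato,
The Cauchy problem for quasi-linear symmetric hyperbolic systems,
Arch. Rational Mech. Anal., 58 (1975), 181--205.

\bibitem{KK} B. L. Keyfitz, H. C. Kranzer,
A system of non-strictly hyperbolic conservation laws arising in elasticity theory,
Arch. Rational Mech. Anal., 72 (1980), 219--241.

\bibitem{Kr} S. N. Kruzhkov,
First order quasilinear equations in several independent variables,
Math. USSR-Sb., 10 (1970), 217--243.

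\bibitem{KXZ} J. Kuang, W. Xiang, Y. Zhang,
Hypersonic similarity for the two dimensional steady potential flow with large data,
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, 37 (2020), 1379--1423.

\bibitem{L} P. D. Lax,
Hyperbolic systems of conservation laws II,
Comm. Pure Appl. Math., 10 (1957), 537--566.

\bibitem{LW} T.-P. Liu, C.-H. Wang,
On a nonstrictly hyperbolic system of conservation laws,
J. Differential Equations, 57 (1985), 1--14.

\bibitem{N} T. Nishida,
Global solution for an initial boundary value problem of a quasilinear hyperbolic
system, Proc. Japan Acad., 44 (1968), 642--646.

\bibitem{NS} T. Nishida, J. Smoller,
Solutions in the large for some nonlinear hyperbolic conservation laws,
Comm. Pure Appl. Math., 26 (1973), 183--200.

\bibitem{P} E. Yu. Panov,
On the theory of generalized entropy solutions of the Cauchy problem for a class of
non-strictly hyperbolic systems of conservation laws,
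Sb. Math., 191 (2000), 121--150.

\bibitem{S1} S. Schochet,
Sufficient conditions for local existence via Glimm's scheme for large BV data,
J. Differential Equations, 89 (1991), 317--354.

\bibitem{S2} S. Schochet,
Resonant nonlinear geometric optics for weak solutions of conservation laws,
J. Differential Equations, 113 (1994), 473--504.

\bibitem{T} B. Temple,
Solutions in the large for the nonlinear hyperbolic conservation laws of gas
dynamics, J. Differential Equations, 41 (1981), 96--161.

\end{thebibliography}
\end{document}
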